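\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Repart}{\operatorname{Re}}
\newcommand{\bs}{\backslash}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{defn}{Definition}

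\title{\textbf{Cohomology of lattices with coefficients in distribution vectors, and automorphic forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Bunke and Olbrich that the cohomology of a lattice in a semi-simple Lie group, with coefficients in the distribution vectors of a Harish-Chandra module, is finite-dimensional and Hausdorff. This was known for cocompact lattices and in real rank one. We also show that this cohomology is computed by automorphic forms. This extends Franke's solution of Borel's conjecture from congruence subgroups and finite-dimensional coefficients to all lattices and all Harish-Chandra modules.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected semi-simple Lie group with finite center, $K$ a maximal compact subgroup and $\Gamma\subset G$ a lattice. For a finite-dimensional representation $V$ of $G$, the cohomology $H^*(\Gamma,V)$ is finite-dimensional by reduction theory \cite{BS,GR}. For congruence subgroups much more is known: Franke \cite{Franke} proved Borel's conjecture that it can be computed from the space $\mathcal A(\Gamma\bs G)$ of automorphic forms.

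Do these two statements survive if $V$ is replaced by the space $V_{-\infty}$ of distribution vectors of an infinite-dimensional Harish-Chandra module? The group $H^0(\Gamma,V_{-\infty})$ consists of the automorphic realizations of the contragredient module $\tilde V$, and the higher groups appear in Patterson's description of the divisor of Selberg zeta functions. Finiteness properties of $\Gamma$ no longer suffice, and it is not even clear that the coboundaries form a closed subspace. In 1995, Bunke and Olbrich \cite{BO1} conjectured that all these groups are finite-dimensional and Hausdorff. They settled real rank one and the cocompact case, leaving open non-uniform lattices of higher rank such as $\mathbf{SL}(3,\mathbb Z)$. We show that, for every lattice, every Harish-Chandra module and every $i$,
$$H^i(\Gamma,V_{-\infty})\cong \Ext^i_{\g,K}\big(\tilde V,\mathcal A(\Gamma\bs G)\big),$$
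and that this space is finite-dimensional and Hausdorff.

Section~\ref{sect:conj} contains the conjecture and a list of the cases known before. The proof follows the chain
$$
H^i(\Gamma,V_{-\infty})
\;\underset{\text{Thm.~\ref{thm:res}, Prop.~\ref{prop:acyclic}}}{\cong}\;
\underset{\text{finite-dimensional by Prop.~\ref{prop:finite}}}{\Ext^i_{\g,K}\big(\tilde V,\T(\Gamma\bs G)\big)}
\;\underset{\text{Prop.~\ref{prop:local}}}{\cong}\;
\Ext^i_{\g,K}\big(\tilde V,\mathcal A(\Gamma\bs G)\big),
$$
where $\T$ stands for functions of uniform moderate growth.

The first isomorphism requires us to solve invariant systems of differential equations on $G/K$ with moderate growth. This is done in Section~\ref{sect:res} by the method of Olbrich and Palmirotta \cite{OP1}. One dualizes, applies the Fourier transform and fixes a $K$-type. The problem then becomes one about a free module with polynomial generators, and the solutions can be summed if the estimates depend polynomially on the $K$-type. In \cite{OP1} such estimates are obtained for $\mathbf{SL}(2,\R)$. We obtain them in every rank by allowing supports to grow by the \emph{logarithm} of the size of the $K$-type. In the Schwartz space this costs only a polynomial factor.

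In Section~\ref{sect:finite} we pass to $\Gamma\bs G$ and prove the conjecture (Thm.~\ref{thm:main}). In Section~\ref{sect:beyond} we replace $\T$ by $\mathcal A$ (Thm.~\ref{thm:aut}). There we use Franke's idea of varying a weight at the cusps. In place of Langlands' theory of Eisenstein series, we use a holomorphic family of Fredholm complexes and the acyclicity lemma of commutative algebra.

\section{The conjecture}\label{sect:conj}

\subsection{Harish-Chandra modules and complexes of invariant differential operators}

In this subsection $G$ may be any real reductive group in Harish-Chandra's class. We fix a Cartan decomposition $\g=\kk\oplus\mathfrak p$ and a compatible invariant form, which is the Killing form for our original group and its restriction for Levi factors. It gives a metric on $X=G/K$ and a Casimir element $\Omega$ in the center $\ZZ(\g)$ of $\U(\g)$. Put $o=eK$ and $|g|=d(o,go)$. Let $\T(G)$ be the space of smooth functions $f$ for which there is an $N$ such that all right derivatives satisfy
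$$|R_uf(g)|\le C_u\,e^{N|g|},\qquad u\in\U(\g).$$
For a lattice $\Gamma$, we set $\T(\Gamma\bs G)=\T(G)^\Gamma$. Its right $K$-finite and $\ZZ(\g)$-finite elements form the space $\mathcal A(\Gamma\bs G)$.

For a finite-dimensional $K$-representation $(\tau,E_\tau)$, let $\UU_\tau=\U(\g)\otimes_{\U(\kk)}E_\tau$. This projective $(\g,K)$-module is the space of distribution sections of $G\times_KE_\tau$ supported at $o$. Homomorphisms $\UU_\tau\to\UU_{\tau'}$ correspond to invariant differential operators \cite[Sect.~2.1]{OP1}.

\begin{defn}
A \emph{standard complex} $\UU_\bullet$ is a complex $\cdots\to\UU_{\tau_1}\to\UU_{\tau_0}\to0$ of $(\g,K)$-modules. It is \emph{of type} $\chi$, for a character $\chi$ of $\ZZ(\g)$, if some power of $\ker\chi$ acts by null-homotopic maps.
\end{defn}

Every Harish-Chandra module has a standard resolution, and this is of type $\chi$ if the module has generalized infinitesimal character $\chi$. For a $(\g,K)$-module $\mathcal W$, we write
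$$C^\bullet(\mathcal W)=\Hom_{\g,K}(\UU_\bullet,\mathcal W)=\Hom_K(E_{\tau_\bullet},\mathcal W).$$
Spaces of functions on $G$ are $(\g,K)$-modules through the right action.

\begin{lem}\label{lem:smooth}
If $\UU_\bullet$ is of type $\chi$, then $1-S=dh+hd$ on $C^\bullet(C^{-\infty}(G))$. Here $h$ is given by right convolution with compactly supported distributions, and $S$ by right convolution with compactly supported smooth functions.
\end{lem}

\begin{proof}
A positive power $\Box$ of $\Omega-\chi(\Omega)$ equals $dk+kd$ with invariant differential operators $k$. It is elliptic on every homogeneous bundle over $X$, so it has an invariant, properly supported parametrix $\Pi$. Since $d$ commutes with $\Box$, the commutator $[\Pi,d]$ is smoothing. For $h=k\Pi$ we get $S=(1-\Box\Pi)-k[\Pi,d]$.
\end{proof}

\subsection{Statement of the conjecture}

Let $G$ again be connected and semi-simple with finite center. For a Harish-Chandra module $V$, let $V_\infty$ be its Casselman--Wallach globalization \cite{Casselman,Wallach,BK} and $V_{-\infty}=(\tilde V_\infty)'$. The groups $H^i(\Gamma,V_{-\infty})$ are topologized by pointwise convergence of cochains.

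\begin{conj}[Bunke--Olbrich, {\cite[Conj.~1.1, finite covolume part]{BO1}}]\label{conj}
If $\Gamma\subset G$ is a lattice, then $H^*(\Gamma,V_{-\infty})$ is finite-dimensional and Hausdorff.
\end{conj}

In \cite{BO1} the lattice is assumed to be torsion-free, which we will not need. The closest earlier results known to us are the following.
\begin{itemize}
\item In degree zero, the statement is Harish-Chandra's finiteness theorem for automorphic forms.
\item Real rank one is treated in \cite{BO1}, by resolving $V_{-\infty}$ with $\Gamma$-acyclic spaces of sections of moderate growth. We keep this plan. The proof there rests on the surjectivity of the single operator $\Omega-c$.
\item Cocompact lattices of any rank are treated in \cite{BO2}. This uses the theorem of Kashiwara and Schmid \cite{KS}, the analogue of our Thm.~\ref{thm:res} without growth conditions.
\item Deitmar and Hilgert \cite{DH} studied the cuspidal part of such cohomology groups for arithmetic groups. Recent work on parabolic cohomology with infinite-dimensional coefficients \cite{BCMP} concerns rank one.
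\item For congruence subgroups, Franke \cite{Franke} showed that $\T(\Gamma\bs G)$ is acyclic for the functor of $\ZZ(\g)$-finite vectors. This gives the second isomorphism of the chain in the introduction for these lattices. He identifies the result with group cohomology for finite-dimensional $V$.
\item The companion problem in \cite{BO1}, where $\Gamma$ is replaced by the nilradical of a parabolic subalgebra, is Casselman's comparison conjecture. It was recently proved by Xiao and Yu \cite{XY}. We do not use it.
\end{itemize}

\section{On the resolution by Schwartz sections}\label{sect:res}

Let $\Sch_\tau$ be the Fréchet space of smooth sections $f$ of $G\times_KE_\tau$ for which all semi-norms $\|e^{N|\cdot|}\Omega^kf\|_{L^2}$ are finite. By ellipticity, this means that all derivatives of $f$ decay faster than every exponential. A standard resolution $\UU_\bullet\to V$ gives a complex $\Sch_{\tau_\bullet}$ and an augmentation $\Sch_{\tau_0}\to V_\infty$, $f\mapsto\int_G g\cdot f(g)\,dg$.

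\begin{thm}\label{thm:res}
For every Harish-Chandra module $V$ with standard resolution $\UU_\bullet$, the sequences
$$\cdots\to\Sch_{\tau_1}\to\Sch_{\tau_0}\to V_\infty\to0,\qquad
0\to\tilde V_{-\infty}\to C^0(\T(G))\to C^1(\T(G))\to\cdots$$
are exact.
\end{thm}

The proof occupies this section. Passing to a finite covering, we assume that $G$ covers the connected real form $G_\R$ of the simply connected complex group $G_\C$. Let $Z$ be the kernel of $G\to G_\R$.

\subsection{Small $K$-types and the Paley-Wiener theorem}

Let $MAN$ be a minimal parabolic subgroup and $W$ the Weyl group of $\aL$. A $K$-type $\tau$ is \emph{small} if $\tau|_M$ is irreducible. If $Z$ is trivial, only the trivial $K$-type will be needed. Fix a small $\tau$.

For $\lambda\in\aL_\C^*$, let $(\pi_\lambda,I^\lambda)$ be the principal series module of $K$-finite functions $v:G\to E_\tau$ with $v(gman)=a^{-\lambda-\rho}\tau(m)^{-1}v(g)$. Restriction to $K$ identifies all $I^\lambda$ with one space $I=\bigoplus_{\delta\in\widehat K}I(\delta)$, which carries the $L^2$-norm and contains $E_\tau$ exactly once. The Fourier transform of a section $f$ is
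$$\hat f(\lambda)=\int_G\pi_\lambda(g)f(g)\,dg .$$
Let $\DD$ be the algebra of invariant differential operators on $G\times_KE_\tau$. We use two facts from \cite[11.A.2 and 11.3]{Wallach}.
\begin{itemize}
\item[(S1)] For every character of $Z$ there is a small $K$-type on which $Z$ acts by this character.
\item[(S2)] There is an isomorphism $D\mapsto\hat D$ from $\DD$ onto $\C[\aL_\C^*]^W$ with $\widehat{Df}=\hat D\hat f$. Moreover, $\UU_\tau\cong I\otimes\DD$ as a module over $K$ and $\DD$.
\end{itemize}

\begin{lem}\label{lem:PW}
\begin{itemize}
\item[(a)] Let $m$ be entire and $W$-invariant with $|m(\lambda)|\le C(1+|\lambda|)^Ne^{R|\Repart\lambda|}$. Then there is an invariant convolution operator, with kernel supported in $\{|g|\le R\}$, that multiplies Fourier transforms by $m$. The kernel is smooth if such a bound holds for every $N\in\mathbb Z$.
\item[(b)] There is a constant $c$ such that every smooth section $f$ supported in $\{|g|\le R\}$ satisfies
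$$\|\Omega^kf\|_{L^2}\le C_k\,e^{cR}\sup_{\lambda\in i\aL^*}(1+|\lambda|)^{2k+c}\|\hat f(\lambda)\|,\qquad k\geq0 .$$
\end{itemize}
\end{lem}

\begin{proof}
(a) We use the Paley-Wiener theorem of Arthur and Delorme \cite{Arthur,Delorme}, in the form given in \cite{OP2}; see also \cite[Thm.~1]{OP1}. The transforms of such kernels are exactly the entire functions of the stated growth that satisfy the intertwining conditions. Each condition is a linear relation between finitely many Taylor coefficients. By (S2), invariant polynomials satisfy these relations. Hence so do invariant entire functions.

(b) An irreducible tempered representation $\pi$ containing $\tau$ is a subquotient of some $I^{\lambda}$, $\lambda=\lambda_\pi$, and has the same $\tau$-spherical function. Therefore $\|\pi(f)\|^2=\langle\hat f(\lambda),\hat f(-\bar\lambda)\rangle$. By Harish-Chandra's Plancherel theorem \cite{HC}, $\|f\|^2_{L^2}$ is the integral of this quantity over finitely many series, with densities of polynomial growth. Comparing infinitesimal characters, we see that $\Repart\lambda_\pi$ is bounded and that $|\operatorname{Im}\lambda_\pi|$ is the length of the continuous parameter of $\pi$. So $\|f\|_{L^2}\le C\sup_{|\Repart\lambda|\le c}(1+|\lambda|)^c\|\hat f(\lambda)\|$. Apply this to $\Omega^kf$ and use the Phragmén--Lindelöf principle.
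\end{proof}

By (S2), the isotypic component $\UU_\tau(\delta)$ has a $\DD$-basis $u_1,\dots,u_d$ with $d=\dim I(\delta)$. Let $q_\delta(\lambda):\C^d\to I(\delta)$ be the polynomial matrix with columns $\hat u_j(\lambda)$. Together, these matrices describe the $(\g,K)$-map
\begin{equation}\label{eq:q}
\UU_\tau\otimes_\DD\C_\lambda\longrightarrow I^\lambda .
\end{equation}
They are all invertible if $I^\lambda$ is irreducible.

Fix an irreducible finite-dimensional spherical representation of $G$ whose highest weight $\omega\in\aL^*$ is regular, with highest weight vector $v_\omega$. Let $\mathcal O$ be the $G$-module of matrix coefficients $g\mapsto\langle gv_\omega,\tilde v\rangle$, and $\mathcal O^n$ the span of their $n$-fold products. Viewed on $K/M$, the space $\mathcal O$ contains the constants, separates points and is closed under conjugation. Hence it generates the algebra of $K$-finite functions, and the spaces $I_n=\mathcal O^n\cdot E_\tau$ exhaust $I$. Multiplication is a surjective $(\g,K)$-map
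\begin{equation}\label{eq:mult}
I^{\lambda+n\omega}\otimes\mathcal O^n\longrightarrow I^\lambda .
\end{equation}
Let $|\delta|$ be the length of the highest weight of $\delta$. Part (a) of the next lemma is a functional equation of Bernstein--Sato type.

\begin{lem}\label{lem:q}
\begin{itemize}
\item[(a)] There are a polynomial $b=\prod_{l=1}^e(\ell_l+c_l)$, with $c_l\in\C$ and real linear forms $\ell_l$ satisfying $\ell_l(\omega)=1$, and integers $n_\delta\ge2$ comparable to $1+|\delta|$, such that
$$q_\delta(\lambda)^{-1}\prod_{j=0}^{n_\delta-1}b(\lambda+j\omega)$$
is polynomial for every $\delta$.
\item[(b)] For $w\in W$ and almost all $\lambda\in i\aL^*$, the operator $q_\delta(\lambda)q_\delta(w\lambda)^{-1}$ is unitary. It maps $\hat f(w\lambda)$ to $\hat f(\lambda)$ for all smooth compactly supported $f$ of $K$-type $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The standard intertwining operators are products of rank one operators. Each factor depends on one coordinate $\langle\lambda,\alpha\rangle$, $\alpha$ a root, and is bijective outside a countable set of values \cite[Chap.~10]{Wallach}. If all factors are bijective and $\Repart\lambda$ is regular, then $I^\lambda$ is isomorphic to a Langlands quotient and hence irreducible. So the zeros of $\det q_\delta$ lie in a countable union of real hyperplanes $\Repart\langle\lambda,\alpha\rangle=\mathrm{const}$. By Baire's theorem and the open mapping theorem, some $\langle\lambda,\alpha\rangle$ is constant on each irreducible component of the zero set. Let $b$ be the product of the $\det q_\delta$ over the $K$-types of $I_1$. Since $\omega$ is regular, $b$ has the required form up to a constant.

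We work with polynomial families, i.e.\ in $I\otimes\C[\lambda]$. By Cramer's rule, $b(\lambda)I_1\subset\C[\lambda]\,\pi_\lambda(\U(\g))E_\tau$. Replace $\lambda$ by $\lambda+j\omega$ and multiply by $\mathcal O^j$. By \eqref{eq:mult} and the identity $(\U(\g)E_\tau)\otimes\mathcal O^j=\U(\g)(E_\tau\otimes\mathcal O^j)$, we get
$$b(\lambda+j\omega)\,I_{j+1}\subset\C[\lambda]\,\pi_\lambda(\U(\g))\,I_j .$$
By induction, $q_\delta(\lambda)^{-1}\prod_{j<n}b(\lambda+j\omega)$ is polynomial whenever $I(\delta)\subset I_n$.

It remains to see that $n=O(1+|\delta|)$ suffices. Choose finitely many dominant weights of $K$, including $0$, such that the highest weight of every $\delta$ is a sum of $O(1+|\delta|)$ of them. Let $\mathcal R$ be the span of the corresponding matrix coefficients. Then $I(\delta)\subset(\mathcal R^j\otimes E_\tau)^M$ for some $j=O(1+|\delta|)$. By Hilbert's theorem, the graded algebra $\bigoplus_j(\mathcal R^j)^M$ and its module $\bigoplus_j(\mathcal R^j\otimes E_\tau)^M$ are finitely generated. For some $C$, their generators lie in $\mathcal O^C$ and in $I_C$, respectively. Thus $(\mathcal R^j\otimes E_\tau)^M\subset I_{Cj+C}$.

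(b) For almost all $\lambda\in i\aL^*$, the map \eqref{eq:q} is bijective at $\lambda$ and at $w\lambda$. Then $J=\bigoplus_\delta q_\delta(\lambda)q_\delta(w\lambda)^{-1}$ is an isomorphism $I^{w\lambda}\to I^\lambda$ of unitary modules. The endomorphism $J^*J$ is the identity on the generating subspace $E_\tau$, so $J$ is unitary. It therefore extends to an intertwining operator of $G$-representations that fixes $E_\tau$. This gives the last claim.
\end{proof}

\subsection{Estimates of polynomial growth in the $K$-type}

We call $\lambda_0\in\aL_\C^*$ \emph{admissible} if it is $W$-regular and $b(\lambda_0+j\omega)\ne0$ for all integers $j\ge0$. For any $\lambda$, the point $\lambda+n\omega$ is admissible if $n$ is large. Fix an admissible $\lambda_0$. Choose algebraically independent generators $D_1,\dots,D_r$ of $\DD$ such that $p_i=\hat D_i$ vanishes at $\lambda_0$. Since $\lambda_0$ is regular, the $p_i$ generate in $\C[\lambda]$ the vanishing ideal of $W\lambda_0$.

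A family $(m_\delta)_{\delta\in\widehat K}$ of entire functions is \emph{tame} if, for some $C$ independent of $\delta$,
$$|m_\delta(\lambda)|\le C\,(1+|\lambda|)^C\,n_\delta^{\,C(1+|\Repart\lambda|)} .$$
Its exponential type is thus $O(\log n_\delta)$.

\begin{lem}\label{lem:mult}
There are a tame family $(m_\delta)$ and $W$-invariant tame families $(m_{\delta,i})$ such that $m_\delta q_\delta^{-1}$ is entire and
$$\sum_{w\in W}m_\delta(w\lambda)+\sum_{i=1}^rp_i(\lambda)\,m_{\delta,i}(\lambda)=1 .$$
\end{lem}

\begin{proof}
Let $s(\zeta)=\sinh(\pi\zeta)/(\pi\zeta)$. For real $y$ we have $|s(iy)|\le(1+y^2)^{-1/2}$; for $|y|\le1$ this follows from the product expansion of the sine. Fix $j_0\geq 1$ larger than all $|\ell_l(\lambda_0)|$, and put
$$\beta_\delta(\lambda)=\prod_{l=1}^e\ \prod_{j=0}^{n_\delta-1}
\frac{\ell_l(\lambda)+c_l+j}{\ell_l(\lambda_0)+c_l+j}\cdot
\frac{s\big(\ell_l(\lambda)/(j+j_0)\big)}{s\big(\ell_l(\lambda_0)/(j+j_0)\big)} .$$
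We have $|iy+c_l+j|\le(j+C)\big(1+y^2/(j+j_0)^2\big)^{1/2}$. So on $i\aL^*$ the factor with index $(l,j)$ is bounded by $1+C/(j+1)$, and $|\beta_\delta|\le Cn_\delta^C$ there. The exponential type of $\beta_\delta$ is at most $C\sum_{j<n_\delta}(j+j_0)^{-1}=O(\log n_\delta)$. By Phragmén--Lindelöf, $(\beta_\delta)$ is tame. Also $\beta_\delta(\lambda_0)=1$, and $\beta_\delta q_\delta^{-1}$ is entire by Lem.~\ref{lem:q}(a).

Choose a polynomial $p_0$ that is $1$ at $\lambda_0$ and $0$ at the other points of $W\lambda_0$. Set $m_\delta=p_0\beta_\delta$. The family $F_\delta=1-\sum_wm_\delta\circ w$ is tame, $W$-invariant and vanishes at $\lambda_0$. Taking divided differences in linear coordinates, we write $F_\delta=\sum_k(\lambda-\lambda_0)_kF_{\delta,k}$. The families $(F_{\delta,k})$ are tame by the maximum principle. Each $p_0\cdot(\lambda-\lambda_0)_k$ lies in the ideal $(p_1,\dots,p_r)$. Hence $p_0F_\delta$ is a combination of the $p_i$ with tame coefficients.

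Summing over $W$, we find that $(\sum_wp_0\circ w)F_\delta$ is a combination of the $p_i$ with invariant tame coefficients. The invariant polynomial $1-\sum_wp_0\circ w$ vanishes at $\lambda_0$, so the same is true of $F_\delta$.
\end{proof}

Let $I_\infty$ be the smooth completion of $I$. Let $\mathcal E$ be the Fréchet space of entire functions $\aL_\C^*\to I_\infty$ that decrease rapidly on every strip $|\Repart\lambda|\le N$. It is a $\DD$-module, and $f\mapsto\hat f$ is a continuous $\DD$-linear map $\Sch_\tau\to\mathcal E$. The Euclidean Fourier transform identifies $\mathcal E$ with the space of smooth functions $\aL\to I_\infty$ all of whose derivatives decay faster than every exponential. The \emph{support} of an element of $\mathcal E$ refers to this picture.

\begin{prop}\label{prop:retract}
There are continuous $\DD$-linear maps $T:\mathcal E\to\Sch_\tau$ and $B_i:\Sch_\tau\to\Sch_\tau$ such that
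\begin{equation}\label{eq:retract}
f=T\hat f+\sum_{i=1}^rD_iB_if,\qquad f\in\Sch_\tau .
\end{equation}
\end{prop}

\begin{proof}
First let $\phi\in\mathcal E$ and $f\in\Sch_\tau$ be of $K$-type $\delta$ and supported in the balls of radius $R$. Define $B_if$ by applying Lem.~\ref{lem:PW}(a) to $m_{\delta,i}$. The $d$ components of $\sum_w(m_\delta q_\delta^{-1}\phi)\circ w$ are $W$-invariant Paley-Wiener functions of type $R+C\log n_\delta$. Apply the corresponding smooth kernels to $u_1,\dots,u_d$, and let $T\phi$ be the sum. Then
$$\widehat{T\phi}(\lambda)=\sum_{w\in W}m_\delta(w\lambda)\,q_\delta(\lambda)q_\delta(w\lambda)^{-1}\phi(w\lambda).$$
The Fourier transform is injective by Lem.~\ref{lem:PW}(b). So these maps are $\DD$-linear, and \eqref{eq:retract} follows from Lem.~\ref{lem:q}(b) and Lem.~\ref{lem:mult}.

The section $T\phi$ is supported in the ball of radius $R+C\log n_\delta$. The unitarity in Lem.~\ref{lem:q}(b), together with Lem.~\ref{lem:PW}(b), gives
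\begin{equation}\label{eq:est}
\|e^{N|\cdot|}\Omega^kT\phi\|_{L^2}\le C_{N,k}\,\big(e^Rn_\delta\big)^{C_N}\sup_{\lambda\in i\aL^*}(1+|\lambda|)^{2k+C}\|\phi(\lambda)\|,
\end{equation}
with constants independent of $R$ and $\delta$. The same estimate holds for $B_if$, with $\hat f$ in place of $\phi$.

A general $\phi\in\mathcal E$ is decomposed by a radial partition of unity and the isotypic projections as $\sum_{R\in\mathbb N}\sum_\delta\phi_{R,\delta}$, with terms as above. For every $N'$, each continuous semi-norm of $\phi_{R,\delta}$ is at most $(e^Rn_\delta)^{-N'}$ times a continuous semi-norm of $\phi$. The same holds in $\Sch_\tau$. The number of $\delta$ with $n_\delta\le n$ grows polynomially in $n$. By \eqref{eq:est}, the maps $T$ and $B_i$ therefore extend continuously. The identities persist by density.
\end{proof}

\subsection{On exactness and closed range}

The remaining reduction, by tensoring with finite-dimensional representations, follows Wallach's proof of the globalization theorem \cite[Chap.~11]{Wallach}.

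\begin{proof}[Proof of Thm.~\ref{thm:res}]
The Hausdorff quotient of $H_0(\Sch_{\tau_\bullet})$ is a smooth Fréchet representation of moderate growth. Its $K$-finite dual is $\tilde V$, since the matrix coefficients of $V$ have moderate growth. By the Casselman--Wallach theorem this quotient is $V_\infty$, and $V\mapsto V_\infty$ is exact.

Let $N_0(V)$ be the closure of zero in $H_0(\Sch_{\tau_\bullet})$, let $N_i(V)=H_i(\Sch_{\tau_\bullet})$ for $i>0$, and let $N_{-1}=0$. These spaces are independent of the resolution. By the above, a short exact sequence of Harish-Chandra modules induces a long exact sequence of the $N_i$. For a finite-dimensional $G$-module $F$, the bundle $G\times_KF$ is $X\times F$, whence $N_i(V\otimes F)=N_i(V)\otimes F$. We have to show that all $N_i$ vanish.

\textit{Step 1: $V=I^{\lambda_0}$ with $\lambda_0$ admissible.} All $q_\delta(\lambda_0)$ are invertible by Lem.~\ref{lem:q}(a). By (S2) and \eqref{eq:q}, the Koszul complex of $D_1,\dots,D_r$ on $\UU_\tau$ resolves $V$. By Prop.~\ref{prop:retract}, the Koszul homology of $\Sch_\tau$ injects continuously into that of $\mathcal E$.

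Over $\C[\lambda]$, the Koszul complex of $p_1,\dots,p_r$ resolves $\bigoplus_w\C_{w\lambda_0}$. It is therefore homotopy equivalent to the sum of the Koszul complexes of the coordinates of $\lambda-w\lambda_0$. On $\mathcal E$, after multiplication by an exponential, each of these is the de Rham complex of $\aL$ with rapidly decaying $I_\infty$-valued coefficients. By the Poincaré lemma, the Koszul homology of $\mathcal E$ is $I_\infty^{|W|}$, placed in degree $0$, and is Hausdorff. Thus $N_*(V)=0$.

\textit{Step 2: every irreducible $V$ is a quotient of a module $Y$ with $N_*(Y)=0$.} By Casselman's subrepresentation theorem applied to $\tilde V$, the module $V$ is a quotient of a principal series induced from some $\sigma\in\widehat M$. By (S1), $\sigma\subset\tau|_M\otimes\sigma'$ with $\tau$ small and $\sigma'$ an irreducible representation of $M/Z$.

Consider the representations of $M/Z$ that occur in $F^N$ for some finite-dimensional $G$-module $F$. They are closed under tensor products and conjugation. They separate points, since $G_\C/N_\C$ is quasi-affine. So all irreducible representations occur. Dually, some $F$ has $\sigma'$, twisted by a character of $A$, as an $MAN$-quotient. Hence $V$ is a quotient of $I^\lambda\otimes F$ for some $\lambda$. By \eqref{eq:mult}, it is a quotient of $Y=I^{\lambda+n\omega}\otimes\mathcal O^n\otimes F$, and Step~1 applies for large $n$.

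\textit{Step 3.} Suppose that $i$ is minimal with $N_i(V)\neq0$ for some $V$. We may take $V$ irreducible. A sequence $0\to V'\to Y\to V\to0$ from Step~2 gives $N_i(V)\cong N_{i-1}(V')=0$, a contradiction.

So the first sequence of the theorem is exact. It consists of Fréchet spaces, so its dual is exact too. This dual is $0\to\tilde V_{-\infty}\to C^\bullet(\Sch'(G))$, where $\Sch'(G)$ is the dual of the space of functions whose derivatives all decay faster than every exponential. We may assume that $V$ has a generalized infinitesimal character. The operator $S$ of Lem.~\ref{lem:smooth} maps $C^\bullet(\Sch'(G))$ into $C^\bullet(\T(G))$, and $h$ preserves both complexes. They therefore have the same cohomology.
\end{proof}

\section{On the finiteness of the cohomology}\label{sect:finite}

\subsection{Reduction theory}\label{sect:red}

After a finite covering, $G$ is the product of a compact group and a group without compact factors. Decomposing $V$ under the compact factor, we may assume that $G$ has no compact factors, provided that we tensor the coefficients with a finite-dimensional unitary $\Gamma$-module $U$. From now on, a function on $\Gamma\bs G$ means a $\Gamma$-equivariant map $G\to U$, and we mostly omit $U$ from the notation.

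By transfer, we may also pass to a subgroup of finite index. By Margulis' theorem \cite{Margulis}, we can thus assume that the image of $\Gamma$ in the adjoint group is a product of lattices, each arithmetic or of real rank one.

Reduction theory (\cite[\S\S12--15]{Borel}, \cite[\S1]{Harder}, \cite{GR}) now provides the following data. There is an abelian subspace $\aL_0\subset\mathfrak p$ whose roots form a root system with a basis $\Delta$ spanning $\aL_0^*$. In the arithmetic case it comes from a maximal $\mathbb Q$-split torus. For $J\subset\Delta$ let $P_J=N_JM_JA_J$ be the standard parabolic subgroup, with $\aL_J=\bigcap_{\beta\in J}\ker\beta$ and $\m_J\perp\aL_J$.

There is also a set $\mathcal Q$ of conjugates of $P_\emptyset$, consisting of finitely many $\Gamma$-conjugacy classes. If $k\in K$ and $kP_\emptyset k^{-1}\in\mathcal Q$, we call $P=kP_Jk^{-1}$ \emph{cuspidal of type} $J$, and we transport the decomposition to $P=NMA$. For $Q\in\mathcal Q$, let $H_Q:G/K\to\aL_0$ be the logarithm of the $A$-component. We shift these maps by constants so that $H_{\gamma Q\gamma^{-1}}(\gamma g)=H_Q(g)$. For $Q\subset P$ with $P$ of type $J$, we say that $g$ is \emph{$c$-reduced for} $(Q,P)$ if $\beta(H_Q(g))\ge-c$ for all $\beta\in J$. Then:
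\begin{itemize}
\item[(R1)] For cuspidal $P=NMA$, the group $\Gamma_P=\Gamma\cap P$ lies in $NM$, and $\Gamma_N=\Gamma\cap N$ is cocompact in $N$. If $P\in\mathcal Q$, then $\Gamma_P$ is cocompact in $NM$.
\item[(R2)] There is a $c$ such that, for every cuspidal $P$ (including $G$), every $g\in G$ is $c$-reduced for some pair $(Q,P)$.
\item[(R3)] For every $c$ there is a $C$ with the following property. If $g$ is $c$-reduced for $(Q,G)$ and $(Q',G)$, then $|H_Q(g)-H_{Q'}(g)|\le C$. If moreover $\alpha(H_Q(g))>C$, then $Q$ and $Q'$ lie in the same cuspidal subgroup of type $\Delta\setminus\{\alpha\}$.
\end{itemize}
A group in Harish-Chandra's class together with a lattice and such data will be called a \emph{cusped pair}.

By (R2), (R3) and mollification, there is a smooth function $\theta:\Gamma\bs G/K\to\aL_0$ such that $\theta=H_Q+O(1)$ at the points reduced for $(Q,G)$. Its right derivatives of each positive order are bounded. Every $\alpha(\theta)$, $\alpha\in\Delta$, is bounded below. By (R1), $1+|\theta(g)|$ is comparable to $1+d(go,\Gamma o)$.

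Let $(H_\alpha)$ be the basis of $\aL_0$ dual to $\Delta$. Let $\mathcal P_\alpha$ be a set of representatives of the $\Gamma$-classes of cuspidal subgroups of type $\Delta\setminus\{\alpha\}$. For $P\in\mathcal P_\alpha$, write $g=nm\exp(xH_\alpha)k$, and let $\Phi_s$ be the geodesic action $x\mapsto x+s$. It commutes with the left action of $P$ and adds $sH_\alpha$ to $H_Q$ for all $Q\subset P$.

Let $\Gamma_M$ be the image of $\Gamma_P$ in $M$. Then $(M,\Gamma_M)$ is again a cusped pair, with the subspace $H_\alpha^\perp\subset\aL_0$, the simple roots $\Delta\setminus\{\alpha\}$, the groups $Q\cap M$ for $Q\subset P$, and the twist $U^{\Gamma_N}$. Indeed, (R1) and (R2) are inherited directly, and (R3) is inherited after applying $\Phi_s$ with $s$ large. Let $\theta_M$ be its function $\theta$, and put
$$\theta_P(g)=\theta_M(m)+xH_\alpha,\qquad t_P=\alpha(\theta_P)-t_0 ,$$
where $t_0$ is a large constant. If $t_P(g)>-1$ and $g$ is reduced for $(Q,P)$, then $\alpha(H_Q(g))$ is large, so $g$ is reduced for $(Q,G)$. From (R2) and (R3) we conclude:
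\begin{itemize}
\item[(R4)] The sets $\Gamma_P\bs\{t_P>-1\}$, $P\in\mathcal P_\alpha$, embed disjointly into $\Gamma\bs G$. On each of them, $\theta=\theta_P+O(1)$. Outside the union of the subsets $\{t_P>1\}$, the function $\alpha(\theta)$ is bounded.
\end{itemize}
We fix a smooth function $\eta:\R\to[0,1]$ with $\eta(t)=0$ for $t\le0$ and $\eta(t)=1$ for $t\ge1$.

\subsection{Acyclicity of sections of moderate growth}

The next proof makes cocycles grow moderately by pushing simplices out of the cusps. Compare the filling estimates in \cite{Leuzinger} and the use of polynomial cohomology in \cite{BaSa}.

\begin{prop}\label{prop:acyclic}
For every $\tau$ and $i>0$, we have $H^i\big(\Gamma,\Hom_K(E_\tau,\T(G))\otimes U\big)=0$.
\end{prop}

\begin{proof}
For $\alpha\in\Delta$, define a smooth $\Gamma$-map $r_\alpha:X\to X$ as follows. On $\{t_P>-1\}$, $P\in\mathcal P_\alpha$, apply $\Phi_{-s}$ with $s=\eta(t_P)t_P$. Extend by equivariance, and by the identity elsewhere. By (R4), $\theta\circ r_\alpha=\theta-\alpha(\theta)H_\alpha+O(1)$. So if $r$ is the composition of all $r_\alpha$, then $r(X)$ is relatively compact modulo $\Gamma$. The map $\Phi_s$ moves points by $|s||H_\alpha|$ and has Lipschitz constant at most $Ce^{C|s|}$. Therefore
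$$d(o,r(y))\le C(1+d(o,y)),\qquad \|dr(y)\|\le Ce^{Cd(o,y)} .$$
Choose $\psi\in C_c^\infty(X)$ whose $\Gamma$-translates sum to $1$ on $r(X)$, and put $\psi_\gamma(y)=\psi(\gamma^{-1}r(y))$.

For $\underline\gamma=(\gamma_0,\dots,\gamma_i)$, put $L=1+\max|\gamma_j|$. Let $\sigma_{\underline\gamma}$ be the smooth simplex that sends $(s_0,\dots,s_i)$ to the minimum point of $\sum s_jd(\cdot,\gamma_jo)^2$. Since $X$ has non-positive curvature, it lies in the ball of radius $L$ and has differential $O(L)$. Put
$$\kappa(\underline\gamma)=\sum_{\underline\gamma'\in\Gamma^{i+1}}\Big(\int_{\sigma_{\underline\gamma}}\psi_{\gamma_0'}\,d\psi_{\gamma_1'}\wedge\dots\wedge d\psi_{\gamma_i'}\Big)\,\underline\gamma' .$$
By Stokes' theorem and $\sum\psi_\gamma=1$, this is an endomorphism of the bar resolution $\C[\Gamma^{\bullet+1}]$ that preserves the augmentation. So it induces the identity on cohomology.

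In each degree, the tuples $\underline\gamma'$ that occur lie in finitely many $\Gamma$-orbits. In $\kappa(\underline\gamma)$ they satisfy $|\gamma_j'|\le CL$, and the absolute values of the coefficients sum to at most $e^{CL}$. Consequently every homogeneous cocycle $c$ is cohomologous to the cocycle $c'=c\circ\kappa$, which satisfies
\begin{equation}\label{eq:moderate}
|R_u\,c'(\gamma_0,\dots,\gamma_i)(g)|\le C_u\,e^{N(|g|+|\gamma_0|+\dots+|\gamma_i|)}
\end{equation}
with $N$ independent of $u$.

Mollifying the suitably normalized characteristic function of the Dirichlet domain at $o$, we obtain a function $\varphi$ on $G/K$ with bounded right derivatives and $\sum_\gamma\varphi(\gamma^{-1}g)=1$. Moreover, $\varphi(\gamma^{-1}g)\neq0$ implies $|\gamma|\le2|g|+C$, and there are at most $Ce^{C|g|}$ such $\gamma$. By \eqref{eq:moderate}, the formula
$$c''(\gamma_1,\dots,\gamma_i)(g)=\sum_{\gamma\in\Gamma}\varphi(\gamma^{-1}g)\,c'(\gamma,\gamma_1,\dots,\gamma_i)(g)$$
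defines a cochain with values of uniform moderate growth. Its coboundary is $c'$.
\end{proof}

\subsection{Change of the weight}

In this subsection $(G,\Gamma)$ is any cusped pair. For $\mu\in\aL_0^*$, let $\LL_\mu$ be the $(\g,K)$-module of smooth $K$-finite functions $f$ on $\Gamma\bs G$ with
$$e^{-\mu(\theta)}R_uf\in L^2(\Gamma\bs G)\quad\text{for all }u\in\U(\g).$$
These spaces increase with each coordinate $\mu(H_\alpha)$. The projection of the unit ball around $g$ to $\Gamma\bs G$ has multiplicity at most $Ce^{C|\theta(g)|}$. So by Sobolev's lemma, $\bigcup_\mu\LL_\mu$ is the $K$-finite part of $\T(\Gamma\bs G)$. We write $\LL^M_\mu$ for the space attached to $(M,\Gamma_M)$ and the restriction of $\mu$. The following lemma is a variant of the weight-shifting arguments in \cite{Franke}.

\begin{lem}\label{lem:wall}
Let $\alpha\in\Delta$ and $0<\epsilon\le1$. Then $\LL_{\mu+\epsilon\alpha}/\LL_\mu=\bigoplus_{P\in\mathcal P_\alpha}\mathcal G_P$. On $\mathcal G_P$, the action of $\ZZ(\g)$ extends, through the Harish-Chandra homomorphism, to an action of $\ZZ(\m)[H_\alpha]$ that commutes with $(\g,K)$. For $z\in\C$ and $s=\Repart z-\mu(H_\alpha)$, the following hold.
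\begin{itemize}
\item[(i)] If $s\notin[0,\epsilon]$, then $H_\alpha-z$ is bijective on $\mathcal G_P$.
\item[(ii)] If $0<s<\epsilon$, then $H_\alpha-z$ is surjective on $\mathcal G_P$. Its kernel on $\Hom_K(E_\tau,\mathcal G_P)$ is isomorphic, as a $\ZZ(\m)$-module, to $\Hom_{K\cap M}(E_\tau,\LL^M_{\mu+s\alpha})$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal F_\nu$ be the module of smooth $K$-finite functions on $\Gamma_PN\bs G$ that are supported in $\{t_P\ge0\}$ and have all right derivatives in $e^{\nu(\theta_P)}L^2$. By (R4) it is a submodule of $\LL_\nu$, and the sum of the quotients $\mathcal G_P=\mathcal F_{\mu+\epsilon\alpha}/\mathcal F_\mu$ injects into $\LL_{\mu+\epsilon\alpha}/\LL_\mu$.

For surjectivity, let $f_P$ be the constant term of $f$, i.e.\ the average over $\Gamma_N\bs N$ of its projection to $U^{\Gamma_N}$. Suppose that $t_P(g)\ge0$. By (R1) and (R2), after moving $g$ by an element of $\Gamma_P$, the norm of $\mathrm{Ad}(g^{-1})$ on $\n$ is at most $Ce^{-t_P(g)}$. Let $(Y_j)$ be a basis of $\g$. The Poincaré inequality for the flat unitary bundle on the compact manifold $\Gamma_N\bs N$ gives
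$$\int_{\Gamma_N\bs N}|f(ng)-f_P(g)|^2\,dn\le Ce^{-2t_P(g)}\sum_j\int_{\Gamma_N\bs N}|R_{Y_j}f(ng)|^2\,dn .$$
Apply this to all $R_uf$. For $f\in\LL_{\mu+\epsilon\alpha}$ we obtain $\eta(t_P)f_P\in\mathcal F_{\mu+\epsilon\alpha}$ and, by (R4), $f-\sum_P\eta(t_P)f_P\in\LL_\mu$.

Now write the elements of $\Hom_K(E_\tau,\mathcal F_\nu)$ as $f(m\exp xH_\alpha)=e^{x\rho_P(H_\alpha)}\varphi(m,x)$. Since $\g=\n+\m+\R H_\alpha+\kk$, we obtain exactly the $K\cap M$-equivariant smooth functions $\varphi$ on $\Gamma_M\bs M\times\R$ with two properties:
\begin{itemize}
\item they are supported in $x\ge t_0-\alpha(\theta_M(m))$;
\item all their derivatives lie in $e^{\nu(\theta_M)+x\nu(H_\alpha)}L^2(dm\,dx)$.
\end{itemize}
The algebra $\ZZ(\m)[H_\alpha]$ acts on these functions, with $H_\alpha$ acting as $\partial_x$. This action comes from left differentiation on $N\bs G$. It therefore commutes with $(\g,K)$ and extends the action of $\ZZ(\g)$.

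The operator $\partial_x-z$ is injective because of the support condition. The only possible preimage of $\varphi$ is
\begin{equation}\label{eq:ode}
\int_0^\infty e^{zy}\varphi(m,x-y)\,dy .
\end{equation}
Translation by $y$ multiplies all our norms by $e^{-y\nu(H_\alpha)}$. Thus $\partial_x-z$ is bijective if $\Repart z<\nu(H_\alpha)$.

Let $\Repart z>\nu(H_\alpha)$, and put $\nu_z=\nu+(\Repart z-\nu(H_\alpha))\alpha$. By the Cauchy--Schwarz inequality and the support condition, $\varphi\mapsto\int_\R e^{-zx}\varphi\,dx$ maps into $\Hom_{K\cap M}(E_\tau,\LL^M_{\nu_z})$. This map has the right inverse $\psi\mapsto e^{zx}\eta'(t_P)\psi$, and it vanishes on the image of $\partial_x-z$. On its kernel, \eqref{eq:ode} equals $-\int_0^\infty e^{-zy}\varphi(m,x+y)\,dy$, which converges in all our norms. So the map identifies the cokernel of $\partial_x-z$.

The weight $\nu_z$ equals $\mu+s\alpha$ both for $\nu=\mu$ and for $\nu=\mu+\epsilon\alpha$. The snake lemma now gives (i) and (ii).
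\end{proof}

Choose a Cartan subalgebra containing $\aL_0$. A character $\chi$ of $\ZZ(\g)$ has a finite set of Harish-Chandra parameters $\Lambda$. We call $\mu$ \emph{$\chi$-regular} if $\mu(H_\alpha)\ne\Repart\Lambda(H_\alpha)$ for all these $\Lambda$ and all $\alpha\in\Delta$.

\begin{prop}\label{prop:finite}
Let $\UU_\bullet$ be of type $\chi$ and let $\mu$ be $\chi$-regular. Then $C^\bullet(\LL_\mu)$ has finite-dimensional cohomology in each degree. If all $\mu(H_\alpha)$ are sufficiently large, this cohomology equals that of $C^\bullet(\T(\Gamma\bs G))$.
\end{prop}

\begin{proof}
The cohomology of $C^\bullet(\mathcal G_P)$ is annihilated by a power of $\ker\chi$, hence by a power of $\prod_\Lambda(H_\alpha-\Lambda(H_\alpha))$. By Lem.~\ref{lem:wall}(i), it vanishes if the interval $[\mu(H_\alpha),\mu(H_\alpha)+\epsilon]$ contains no $\Repart\Lambda(H_\alpha)$. So the cohomology of $C^\bullet(\LL_\mu)$ does not change as long as no coordinate of $\mu$ meets one of these finitely many values. Passing to the direct limit, we get the second claim.

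For the first claim we argue as Cartan and Serre do for coherent sheaves. Let $\mu'=\mu-\epsilon\sum_{\alpha\in\Delta}\alpha$ with $\epsilon$ small. By the above and Lem.~\ref{lem:smooth}, $S:C^\bullet(\LL_{\mu'})\to C^\bullet(\LL_\mu)$ is a quasi-isomorphism of Fréchet complexes. In each degree it maps a neighbourhood of zero to a bounded subset of $C^i(\LL_{\mu'})$. Since $\sum\alpha(\theta)$ is proper and bounded below, such a set is relatively compact in $C^i(\LL_\mu)$ by Rellich's lemma. So $S$ is compact.

The map $(f,f')\mapsto Sf+df'$, with $f$ a cocycle in $C^i(\LL_{\mu'})$ and $f'\in C^{i-1}(\LL_\mu)$, is onto the cocycles of $C^i(\LL_\mu)$. By Schwartz's theorem on compact perturbations of surjections \cite{Schwartz}, the coboundaries have finite codimension in the cocycles.
\end{proof}

We can now settle Conj.~\ref{conj}.

\begin{thm}\label{thm:main}
Let $G$ be a connected semi-simple Lie group with finite center, $\Gamma\subset G$ a lattice and $V$ a Harish-Chandra module. Then, for all $i$,
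$$H^i(\Gamma,V_{-\infty})\cong\Ext^i_{\g,K}\big(\tilde V,\T(\Gamma\bs G)\big).$$
This space is finite-dimensional and Hausdorff, and it vanishes for $i>\dim X$. The homology $H_i(\Gamma,\tilde V_\infty)$ is finite-dimensional, Hausdorff and dual to it.
\end{thm}

\begin{proof}
We make the reductions of Sect.~\ref{sect:red}, and we may assume that $\tilde V$ has a generalized infinitesimal character. Take a standard resolution of $\tilde V$. By Thm.~\ref{thm:res} and Prop.~\ref{prop:acyclic}, $C^\bullet(\T(G))$ is a resolution of $V_{-\infty}$ by $\Gamma$-acyclic modules. This gives the isomorphism, and Prop.~\ref{prop:finite} gives finite dimension. The vanishing holds because $\Gamma$ acts properly on the contractible manifold $X$.

The trivial $\C\Gamma$-module has a resolution by finitely generated free modules \cite{BS,GR}. So the cochain complex is topologically homotopy equivalent to a complex of finite powers of $V_{-\infty}$. These are duals of nuclear Fréchet spaces. By the open mapping theorem, finite-dimensionality of the cohomology forces the differentials to have closed range. The same then holds for the predual complex, which computes $H_*(\Gamma,\tilde V_\infty)$. The remaining claims follow from the Hahn--Banach theorem.
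\end{proof}

\section{Going beyond: automorphic forms}\label{sect:beyond}

\subsection{Vanishing of local cohomology}

Let $(G,\Gamma)$ be a cusped pair. For a $\ZZ(\g)$-module $\mathcal W$, let $H^i_\chi(\mathcal W)$ be its local cohomology at $\ker\chi$. These are the derived functors of the submodule of vectors annihilated by a power of $\ker\chi$. They commute with direct limits. If the action extends to a finite commutative $\ZZ(\g)$-algebra, then $H^i_\chi$ is the sum of the local cohomologies at the maximal ideals above $\chi$.

\begin{prop}\label{prop:local}
Let $\mu$ be $\chi$-regular with $\langle\mu,\alpha\rangle>0$ for all $\alpha\in\Delta$. Then $H^i_\chi(\LL_\mu)=0$ for $i>0$.
\end{prop}

We first set up a family of complexes of Hilbert spaces. Fix $\tau$ and put $\LL_\mu(\tau)=\Hom_K(E_\tau,\LL_\mu)$. Choose formally self-adjoint generators $z_1=\Omega,z_2,\dots,z_\ell$ of $\ZZ(\g)$, of degrees $d_1=2,d_2,\dots,d_\ell$. They need not be independent. Then $\LL_\mu(\tau)$ is a module over the polynomial ring in $\ell$ variables, and characters of $\ZZ(\g)$ are points $w\in\C^\ell$. At all other points the local cohomology $H^*_w$ is zero.

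Let $\mathcal H^k$ be the Sobolev space of sections of type $\tau$ on $\Gamma\bs G$ whose right derivatives up to order $k$ are in $L^2$. For $J\subset\{1,\dots,\ell\}$, put $k_J=\sum_{j\notin J}d_j$. Consider the Koszul complex
$$\mathcal K_\mu(w)=\bigoplus_J\mathcal H^{k_J}e_J,\qquad d=\sum_j\big(e^{-\mu(\theta)}z_je^{\mu(\theta)}-w_j\big)\,e_j\wedge .$$
Its differential is bounded and depends polynomially on $(\mu,w)$.

The operator $e^{-\mu(\theta)}\Omega e^{\mu(\theta)}-w_1$ induces bijections $\mathcal H^{k+2}/\mathcal H^\infty\to\mathcal H^k/\mathcal H^\infty$. To see this, use an invariant, properly supported parametrix of $\Omega-w_1$ and integrate its local estimates on $G$ over $\Gamma\bs G$. It follows that $\mathcal K_\mu(w)$ is quasi-isomorphic to its subcomplex of smooth vectors. That subcomplex is isomorphic to the Koszul complex of the $z_j-w_j$ on $\LL_\mu(\tau)$.

Replacing spectral theory by Fredholm theory, as we do next, is in the spirit of Bernstein and Lapid \cite{BL}.

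\begin{lem}\label{lem:PS}
Suppose that $\mathcal K_\mu(w^0)$ has finite-dimensional cohomology. Suppose also that $H^i_w(\LL_\mu(\tau))=0$ for all $i>0$ and all $w\notin\R^\ell$ near $w^0$. Then $H^i_{w^0}(\LL_\mu(\tau))=0$ for $i>0$.
\end{lem}

\begin{proof}
The complex $\mathcal K_\mu(w^0)$ is the direct sum of its cohomology and a contractible complex of Hilbert spaces. We apply the homological perturbation lemma, whose series converge for $w$ near $w^0$. It shows that $\mathcal K_\mu(w)$ is homotopy equivalent, holomorphically in $w$, to a complex $F^0\to\dots\to F^\ell$ of trivial holomorphic bundles of finite rank. Let $\mathcal N_i$ be the homology sheaves of the dual complex. They are coherent.

Let $\mathcal O_w$ be the local ring of holomorphic functions at $w$, and let $\mathcal M$ be an $\mathcal O_w$-module of finite length. Over the polynomial ring, $\Ext^i(\mathcal M,\LL_\mu(\tau))$ is the Koszul cohomology of the operators $z_j\otimes1-1\otimes w_j$ on $\LL_\mu(\tau)\otimes\mathcal M^*$. By induction on the length, we may replace the smooth complex by $\mathcal K_\mu$. So this group is $H^i(F^\bullet\otimes_{\mathcal O_w}\mathcal M^*)$.

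Let $\mathcal M$ run through the quotients of $\mathcal O_w$ by the powers of its maximal ideal. The limit of the $\mathcal M^*$ is the injective hull $\mathcal I_w$ of the residue field. Hence
$$H^i_w(\LL_\mu(\tau))\cong\Hom_{\mathcal O_w}\big((\mathcal N_i)_w,\mathcal I_w\big),$$
which vanishes if and only if $(\mathcal N_i)_w=0$.

For $i>0$, the support of $\mathcal N_i$ is therefore a complex analytic set contained in $\R^\ell$. Such a set is discrete. At $w^0$ we thus have a complex of free modules in degrees $0,\dots,\ell$, over a regular local ring of dimension $\ell$, whose homology in positive degrees has finite length. By the acyclicity lemma of Peskine and Szpiro \cite[Chap.~I, Lemme~1.8]{PS}, this homology is zero.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:local}]
We fix $\tau$ and use induction on $|\Delta|$. If $\Delta$ is empty, the argument below involves no change of weight and needs no induction hypothesis.

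\textit{Non-real characters.} Suppose that $\chi(z_j)\notin\R$ for some $j$. The operator $z_j$ is essentially self-adjoint on the smooth vectors of $L^2(\Gamma\bs G)$ \cite{NS}, and its resolvent commutes with $G$. So $z_j-\chi(z_j)$ is bijective on $\LL_0(\tau)$, and $\mathcal K_0(\chi)$ is exact. Exactness of a finite complex of Hilbert spaces is an open condition. Hence $\mathcal K_{t\mu}(\chi)$ is exact for small $t>0$, and $H^*_\chi(\LL_{t\mu}(\tau))=0$.

All $\mu(H_\alpha)$ are positive. For generic small $t$, we can therefore join $t\mu$ to $\mu$ by finitely many segments $[\nu,\nu+\epsilon\alpha]$, $0<\epsilon\le1$, which have $\chi$-regular endpoints and stay in the open dominant chamber. By the long exact sequence, it suffices to show for each segment that $H^i_\chi(\mathcal G)=0$ for $i>0$, where $\mathcal G=\Hom_K(E_\tau,\mathcal G_P)$ is as in Lem.~\ref{lem:wall}.

This group is the sum of the local cohomologies at the characters $(\chi',z)$ of $\ZZ(\m)[H_\alpha]$ above $\chi$. The parameters of $\chi'$ are restrictions of parameters $\Lambda$ of $\chi$ with $\Lambda(H_\alpha)=z$. Put $s=\Repart z-\nu(H_\alpha)$. By regularity, $s\ne0$ and $s\neq\epsilon$. So $H_\alpha-z$ is surjective on $\mathcal G$, and
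$$H^i_{(\chi',z)}(\mathcal G)=H^i_{\chi'}\Big(\bigcup_n\ker(H_\alpha-z)^n\Big).$$
If $s\notin[0,\epsilon]$, this is zero. Otherwise each $\ker(H_\alpha-z)^n$ is an iterated extension of copies of $\Hom_{K\cap M}(E_\tau,\LL^M_{\nu+s\alpha})$.

We check that the induction hypothesis applies to this module. The weight $\nu+s\alpha$ lies on our segment, so its restriction to $H_\alpha^\perp$ is strictly dominant. The basis of $H_\alpha^\perp$ dual to $\Delta\setminus\{\alpha\}$ consists of elements $H_\beta'\in H_\beta+\R H_\alpha$. For $\Lambda$ as above, $\nu+s\alpha-\Repart\Lambda$ vanishes on $H_\alpha$. Thus
$$(\nu+s\alpha-\Repart\Lambda)(H'_\beta)=\nu(H_\beta)-\Repart\Lambda(H_\beta)\neq0,$$
and the restricted weight is $\chi'$-regular. By induction, $H^i_{(\chi',z)}(\mathcal G)=0$ for $i>0$.

\textit{Real characters.} Now let $\chi\in\R^\ell$. The Koszul complex of the $z_j-\chi(z_j)$ on $\UU_\tau$ is a standard complex of type $\chi$. By Prop.~\ref{prop:finite}, $\mathcal K_\mu(\chi)$ has finite-dimensional cohomology. The weight $\mu$ is regular for all characters near $\chi$, so the first case applies to the non-real ones. Lem.~\ref{lem:PS} completes the proof.
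\end{proof}

\subsection{Borel's conjecture for arbitrary lattices and coefficients}

\begin{thm}\label{thm:aut}
Let $G$ be a connected semi-simple Lie group with finite center, $\Gamma\subset G$ a lattice and $V$ a Harish-Chandra module. Then the inclusion $\mathcal A(\Gamma\bs G)\subset\T(\Gamma\bs G)$ induces isomorphisms
$$\Ext^i_{\g,K}\big(\tilde V,\mathcal A(\Gamma\bs G)\big)\cong H^i(\Gamma,V_{-\infty}),\qquad i\ge0 .$$
In particular, for finite-dimensional $V$ and every lattice, congruence or not,
$$H^i(\Gamma,V)\cong H^i\big(\g,K;\mathcal A(\Gamma\bs G)\otimes V\big).$$
\end{thm}

\begin{proof}
We make the reductions of Sect.~\ref{sect:red} and assume that $\tilde V$ has generalized infinitesimal character $\chi$. Take a standard resolution of $\tilde V$. Let $\T_K$ be the $K$-finite part of $\T(\Gamma\bs G)$. Only the summand $\mathcal A_\chi=H^0_\chi(\T_K)$ of $\mathcal A(\Gamma\bs G)$ contributes to the left hand side. By Thm.~\ref{thm:main}, we must show that $C^\bullet(\mathcal W)$ is exact for $\mathcal W=\T_K/\mathcal A_\chi$.

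The module $\T_K$ is the direct limit of the $\LL_\mu$ with $\mu$ strictly dominant and $\chi$-regular. So $H^i_\chi(\T_K)=0$ for $i>0$ by Prop.~\ref{prop:local}, and $H^i_\chi(\mathcal W)=0$ for all $i\ge0$. Hence the Koszul complex of the $z_j-\chi(z_j)$ on $\mathcal W$ is exact. The same is then true of the total Koszul complex of $C^\bullet(\mathcal W)$.

Suppose that $H^i(C^\bullet(\mathcal W))$ is the first non-zero cohomology group. It is annihilated by a power of $\ker\chi$, so it contains a non-zero class annihilated by $\ker\chi$. This class survives in degree $i$ of the total complex, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Arthur} J.~Arthur, \emph{A Paley-Wiener theorem for real reductive groups}, Acta Math. 150 (1983).
\bibitem{BaSa} U.~Bader, R.~Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.
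\bibitem{BK} J.~Bernstein, B.~Krötz, \emph{Smooth Fréchet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014).
\bibitem{BL} J.~Bernstein, E.~Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).
\bibitem{Borel} A.~Borel, \emph{Introduction aux groupes arithmétiques}, Hermann, 1969.
\bibitem{BS} A.~Borel, J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem{BCMP} R.~Bruggeman, Y.~Choie, R.~Miatello, A.~Pohl, \emph{Cusp forms and parabolic cohomology classes for symmetric spaces of rank one}, arXiv:2605.02599.
\bibitem{BO1} U.~Bunke, M.~Olbrich, \emph{Cohomological properties of the smooth globalization of a Harish-Chandra module}, arXiv:math/9508203.
\bibitem{BO2} U.~Bunke, M.~Olbrich, \emph{Cohomological properties of the canonical globalizations of Harish-Chandra modules}, Ann. Global Anal. Geom. 15 (1997).
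\bibitem{Casselman} W.~Casselman, \emph{Canonical extensions of Harish-Chandra modules to representations of $G$}, Canad. J. Math. 41 (1989).
\bibitem{DH} A.~Deitmar, J.~Hilgert, \emph{Cohomology of arithmetic groups with infinite dimensional coefficient spaces}, Doc. Math. 10 (2005).
\bibitem{Delorme} P.~Delorme, \emph{Sur le théorème de Paley-Wiener d'Arthur}, Ann. of Math. 162 (2005).
\bibitem{Franke} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. École Norm. Sup. 31 (1998).
\bibitem{GR} H.~Garland, M.~S.~Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970).
\bibitem{Harder} G.~Harder, \emph{A Gauss-Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. École Norm. Sup. 4 (1971).
\bibitem{HC} Harish-Chandra, \emph{Harmonic analysis on real reductive groups III}, Ann. of Math. 104 (1976).
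\bibitem{KS} M.~Kashiwara, W.~Schmid, \emph{Quasi-equivariant $\mathcal D$-modules, equivariant derived category, and representations of reductive Lie groups}, in: Lie Theory and Geometry, Progr. Math. 123, Birkhäuser, 1994.
\bibitem{Leuzinger} E.~Leuzinger, \emph{On polyhedral retracts and compactifications of locally symmetric spaces}, Differential Geom. Appl. 20 (2004).
\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
\bibitem{NS} E.~Nelson, W.~F.~Stinespring, \emph{Representation of elliptic operators in an enveloping algebra}, Amer. J. Math. 81 (1959).
\bibitem{OP1} M.~Olbrich, G.~Palmirotta, \emph{Solvability of invariant systems of differential equations on $\mathbb H^2$ and beyond}, arXiv preprint, 2022.
\bibitem{OP2} M.~Olbrich, G.~Palmirotta, \emph{A topological Paley-Wiener-Schwartz theorem for sections of homogeneous vector bundles on $G/K$}, arXiv preprint, 2022.
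\bibitem{PS} C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IHÉS 42 (1973).
\bibitem{Schwartz} L.~Schwartz, \emph{Homomorphismes et applications complètement continues}, C. R. Acad. Sci. Paris 236 (1953).
\bibitem{Wallach} N.~R.~Wallach, \emph{Real Reductive Groups II}, Academic Press, 1992.
\bibitem{XY} J.~Xiao, J.~Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.
\end{thebibliography}

\end{document}
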